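\documentclass[12pt,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bW}{\overline{W}}
\newcommand{\Fol}{\operatorname{\textup{F\o l}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{On the isoperimetric problem for large volumes on solvable Lie groups with a left-invariant Finsler structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
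\maketitle
\tableofcontents

\section{Introduction}

This paper takes up the left-invariant isoperimetric problem posed by Myrikova \cite{Myr} on the Finsler Lobachevsky plane, the simplest nonabelian solvable Lie group. She found the optimal contours explicitly. For large areas their length grows linearly, and the slope is read off from the convex body that defines the Finsler structure.

In higher dimensions exact minimizers are rarely known. The Riemannian Heisenberg space was settled only recently \cite{EM}, and for the geometry $\mathrm{Sol}$ the answer remains conjectural \cite{DM}. For a general group the basic question is therefore to find a sharp isoperimetric inequality for large volumes. On a non-unimodular solvable group the least perimeter $I(v)$ of a set of volume $v$ is asymptotically linear, as in \cite{Myr}; see \cite{MMPR} for dimension three. On a group of polynomial growth it is comparable to a power of $v$. The remaining solvable groups are unimodular and have exponential growth. For Riemannian metrics on them $I(v)$ lies between two multiples of $v/\log v$ \cite{CSC,Pit2}. The same is true for polycyclic groups of exponential growth \cite{CSC,Pit1}.

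We find the sharp constant in this last case. For every simply connected unimodular solvable Lie group of exponential growth, and every left-invariant Finsler or sub-Finsler structure on it, we prove that
\[
I(v)=(\varkappa+o(1))\,\frac{v}{\log v},\qquad v\to\infty
\]
(Theorem \ref{thm-lie}). The number $\varkappa$ is given by the finite-dimensional problem \eqref{FP}: it is the least anisotropic Cheeger constant in an explicit family of polytopes, whose facet normals are the roots of the Lie algebra. We construct asymptotically optimal sets (Theorem \ref{thm-sets}). The same formula holds on every Cayley graph of every virtually polycyclic group of exponential growth. In particular, the limit of $\frac1n\log\Fol(n)$ for the F\o lner function of such a group exists and equals $\varkappa$ (Theorem \ref{thm-discrete}).

The main step is Proposition \ref{prop-loc}. It assigns to most points of an arbitrary set of small perimeter a position in one of the polytopes. A calibration of the polytope can then be pulled back to the group. Several ingredients come from other work. The refinement argument in Proposition \ref{prop-corr} is that of Christ \cite{Chr}, which was combined with Lie brackets by Tao and Wright \cite{TW}. Measuring boxes by determinants of brackets goes back to Nagel, Stein and Wainger \cite{NSW}. Corollary \ref{cor-T} is a version of Tessera's controlled F\o lner pairs \cite{Tes}.

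The results closest to ours concern other classes of groups. For sharp constants in polynomial growth see Pansu \cite{Pan} and the preprint \cite{Muk}. Stankov \cite{Sta} computed the F\o lner functions of lamplighter groups for particular generators. Pittet and Stankov \cite{PS} expressed the best constant in the inequality of \cite{CSC} through the exponential rate of the F\o lner function. For the groups treated here I know of no earlier proof that this rate exists. Our results are asymptotic: they do not identify the exact minimizers of a fixed volume.

\section{Geometric statement of the problem}

Let $G$ be a simply connected unimodular solvable Lie group of exponential growth, with Lie algebra $\fg$. Fix a Haar measure $|\cdot|$ and an auxiliary left-invariant Riemannian metric with this volume. Let $B_r$ be the open ball of radius $r$ about the identity, and put $B=B_1$.

Let $W\subset\fg$ be a compact convex set that contains $0$ in its relative interior and generates $\fg$ as a Lie algebra. We assume neither symmetry nor smoothness. The support function of $W$ is denoted by $h_W$. Let $F\subset G$ be a bounded set of finite Riemannian perimeter, and let $N$ be its outer unit conormal, carried to $\fg^*$ by left translations. Put
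\[
P(F)=\int_{\partial^*F}h_W(N)\,dA .
\]
If $W$ is the unit ball of the metric, $P$ is the Riemannian area. In dimension two, the Finsler length of \cite{Myr} has this form, with $W$ the rotated polar of the unit ball. We study the problem
\begin{equation}\label{GP}\tag{GP}
I(v)=\inf\{P(F):\ |F|=v\}.
\end{equation}

There is a parallel discrete problem. Let $\Gamma$ be a virtually polycyclic group of exponential growth with a finite symmetric generating set $S$. For a finite set $F\subset\Gamma$ let $|F|$ be its cardinality, and put
\[
\partial F=\{x\in F:\ xS\not\subset F\},\qquad P(F)=|\partial F|.
\]
The function $I$ is again defined by \eqref{GP}, and $\Fol(n)$ is the least $v\geq1$ with $I(v)\le v/n$.

Some subgroup $\Gamma_0\subset\Gamma$ of finite index is a cocompact lattice in a simply connected solvable Lie group $G$ \cite[Theorems 3.1 and 4.28]{Rag}. This $G$ is unimodular and has exponential growth. Fix a bounded Borel fundamental domain $D$, so that $G=\bigsqcup_{\gamma\in\Gamma_0}\gamma D$, and normalize $|D|=1$. Write $\Gamma=\bigsqcup_{\gamma\in\Gamma_0}\gamma Q$ with $Q$ finite. We call the sets $\gamma Q$ \emph{cells}. Every function on $G$ will also be regarded as a function on $\Gamma$, whose value on the cell $\gamma Q$ is its value at $\gamma$.

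The letter $C$ denotes positive constants that may change from line to line. They depend only on the groups, their structures, and data explicitly fixed beforehand.

\section{Passage to a finite-dimensional problem}

\subsection{Roots and the function $w$}

By Lie's theorem, $\Ad G$ is triangular over $\mathbb C$. The logarithms of the moduli of its diagonal entries are homomorphisms $\alpha:G\to\R$. Let $\cR$ be the set of the nonzero ones, which we call \emph{roots}. A connected solvable Lie group has polynomial growth exactly when it has no roots \cite{Gui,Jen}. Hence $\cR\ne\varnothing$. Put
\[
\pi=(\alpha)_{\alpha\in\cR}:G\to\R^{\cR},\qquad \fa=\pi(G).
\]
Thus $\fa$ is a nonzero subspace of $\R^\cR$. Inequalities between vectors of $\R^\cR$ are meant coordinatewise, and $\mathbf 1=(1,\dots,1)$.

Choose a Cartan subalgebra of $\fg$ and group its generalized weight spaces by the real part of the weight. This gives
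\[
\fg=\fg_0\oplus\bigoplus_{\alpha\in\cR}\fg_\alpha,\qquad [\fg_\alpha,\fg_{\alpha'}]\subset\fg_{\alpha+\alpha'},\qquad \sum_{\alpha}(\dim\fg_\alpha)\,\alpha=0 .
\]
The last identity expresses unimodularity. Let $G_0$ be the connected subgroup with Lie algebra $\fg_0$. It acts on $\fg_\alpha\otimes\mathbb C$ by triangular matrices, and the diagonal entries of $k\in G_0$ have modulus $e^{\alpha(k)}$. This also holds for $\alpha=0$, so $G_0$ has polynomial growth.

The spaces $\fg_\alpha$, $\alpha\in\cR$, generate a nilpotent ideal $\fe\subset[\fg,\fg]$. The closed normal subgroup $E=\exp\fe$ is the exponential radical \cite{Osi}, and $G=EG_0$. Haar measure on $E$ is Lebesgue measure on $\fe$, and conjugation by $G$ preserves it.

Call the elements of $\fg_\alpha$, $\alpha\in\cR$, \emph{letters}. A \emph{bracket basis} is a basis of $\fe$ whose elements are written as iterated brackets of letters; single letters are allowed. Its \emph{type} is the vector $n\in\Z^\cR$, where $n_\alpha$ is the total number of occurrences of letters from $\fg_\alpha$. There are finitely many types. Let $\mathcal N$ be the set of those that are maximal in the coordinatewise order, and put
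\[
w(\theta)=\max_{n\in\mathcal N}\sum_\alpha n_\alpha\theta_\alpha,\qquad
\Delta=\{\theta\in\R^\cR:\ \theta\ge0,\ w(\theta)\le1\}.
\]
For $\theta\ge0$ the maximum may equally be taken over all types. Since bases of the spaces $\fg_\alpha$ extend to a bracket basis, $\Delta$ is a compact convex polytope. Every type satisfies $\sum n_\alpha\alpha=\sum(\dim\fg_\alpha)\alpha=0$. Therefore
\begin{equation}\label{w-inv}
w(\theta+a)=w(\theta)\qquad (a\in\fa).
\end{equation}
If $\fe$ is abelian, then simply $w(\theta)=\sum(\dim\fg_\alpha)\theta_\alpha$.

\subsection{The constant $\varkappa$}

For the problem on $G$ put $\bW=d\pi(W)\subset\fa$.

For the problem on $\Gamma$, call $\omega:\Gamma\times S\to[0,1]$ a \emph{flow} if $\sum_s\omega(x,s)\le1$ for all $x$. Put $\Div\omega(x)=\sum_s\bigl(\omega(x,s)-\omega(xs^{-1},s)\bigr)$. Then
\begin{equation}\label{flow}
\sum_{x\in F}\Div\omega(x)\le|\partial F|.
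\end{equation}
In this case let $\bW\subset\fa$ be the polytope formed by the mean drifts
\[
\bar\omega=\frac1{|Q|}\sum_{x\in Q}\sum_{s\in S}\omega(x,s)\bigl(\pi(xs)-\pi(x)\bigr)
\]
of the $\Gamma_0$-invariant flows with zero divergence. If $\Gamma=\Gamma_0$, it is the convex hull of $\pi(S)$. Linear programming duality gives, for $\xi\in\fa^*$,
\begin{equation}\label{cell}
h_{\bW}(\xi)=\min_q\frac1{|Q|}\sum_{x\in Q}\max_{s\in S}\Bigl(\xi\bigl(\pi(xs)-\pi(x)\bigr)+q(xs)-q(x)\Bigr)_+ ,
\end{equation}
where $q$ runs over the $\Gamma_0$-invariant functions on $\Gamma$.

In both cases $\bW$ is a neighbourhood of $0$ in $\fa$. On $G$ this holds because $d\pi$ vanishes on brackets. On $\Gamma$, the $\Gamma_0$-translates of a path from the identity to $\gamma\in\Gamma_0$ give a flow whose drift is a positive multiple of $\pi(\gamma)$, and $\pi(\Gamma_0)$ spans $\fa$.

The anisotropic Cheeger constant of a compact convex set $K\subset\fa$ is
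\[
\Ch(K)=\inf\Bigl\{\int_\fa h_{\bW}(-d\varphi)\Big/\!\int_\fa\varphi\ :\ \varphi\in C^\infty(\fa),\ \varphi\ge0,\ \varphi\not\equiv0,\ \operatorname{supp}\varphi\subset K\Bigr\}.
\]
By the coarea formula, it is the least ratio of anisotropic perimeter to volume among subsets of $K$. It is $+\infty$ if $K$ has empty interior. Our finite-dimensional problem is
\begin{equation}\label{FP}\tag{FP}
\varkappa=\inf_{\theta\in\Delta}\Ch(K_\theta),\qquad K_\theta=\{a\in\fa:\ a\le\theta\}.
\end{equation}
By \eqref{w-inv} we have $\theta-K_\theta\subset\Delta$. So these polytopes are uniformly bounded, and $0<\varkappa<\infty$.

We shall need the dual form of \eqref{FP}.

\begin{proposition}\label{prop-cal}
Let $0<\varkappa'<\varkappa$. There are finitely many vectors $\bar\omega_j\in\bW$ and nonnegative functions $\zeta_j\in C_c^\infty(\R^\cR)$ with $\sum\zeta_j\le1$ such that
\[
-\sum_j d\zeta_j(\bar\omega_j)>\varkappa'\quad\text{on }\Delta .
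\]
\end{proposition}

\begin{proof}
The functions $-\sum d\zeta_j(\bar\omega_j)$ form a convex subset of $C(\Delta)$. Suppose that it misses the open convex set $\{f>\varkappa'\}$. By the Hahn--Banach theorem there is a probability measure on $\Delta$ against which all these functions have integral at most $\varkappa'$.

Convolve this measure with a mollifier supported in $\varepsilon\Delta$. We obtain a smooth probability density $m$, supported in $(1+\varepsilon)\Delta$, with the same property. Integration by parts gives $\int\sum\zeta_j\,dm(\bar\omega_j)\le\varkappa'$ for all admissible $\zeta_j,\bar\omega_j$. Using fine partitions of unity we get $\int h_{\bW}(dm|_\fa)\le\varkappa'$.

For $\theta\in(1+\varepsilon)\Delta$, the function $a\mapsto m(\theta-a)$ on $\fa$ is supported in $K_\theta$, and $\Ch(K_\theta)\ge\varkappa/(1+\varepsilon)$. By Fubini's theorem, $\int h_{\bW}(dm|_\fa)\ge\varkappa/(1+\varepsilon)$. For small $\varepsilon$ this is a contradiction.
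\end{proof}

\section{Volume estimates}

\subsection{Boxes}

Fix a basis in each $\fg_\alpha$, $\alpha\in\cR$. For an iterated bracket $b$ of these basis letters, let $\theta(b)$ be the sum of $\theta_\alpha$ over its letters. For $\theta\ge0$ let $\Lambda_\theta\subset\fe$ be the convex hull of all the vectors $\pm e^{\theta(b)}b$. It contains the fixed neighbourhood $\Lambda_0$ of the origin. Its volume is comparable to the largest determinant formed from these vectors, hence to $e^{w(\theta)}$.

Moreover $[\Lambda_\theta,\Lambda_\theta]\subset\Lambda_\theta$. Since $\fe$ is nilpotent, the Campbell--Hausdorff formula gives
\begin{equation}\label{BCH}
\bigl(\exp(t\Lambda_\theta)\bigr)^t\subset\exp(t^C\Lambda_\theta)\qquad (t=2,3,\dots).
\end{equation}
Choose a compact set $E_1\subset E$ and a compact symmetric neighbourhood $U$ of the identity in $G_0$ such that $B\subset E_1U$.

\begin{proposition}\label{prop-box}
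The following holds for all $\theta\ge0$ and all integers $t\ge2$, with $C$ independent of $\theta$ and $t$.
\begin{enumerate}
\item $|\exp(\Lambda_\theta)B|\ge C^{-1}e^{w(\theta)}$. For fixed $\rho$, also $|\exp(t\Lambda_\theta)B_\rho|\le t^Ce^{w(\theta)}$.
\item Let $g_1,\dots,g_t\in B$ satisfy $\pi(g_1\cdots g_j)\le\theta$ for all $j$. Then $g_1\cdots g_t$ belongs to $\exp(t^C\Lambda_\theta)U^t$. The set of all such products has volume at most $t^Ce^{w(\theta)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. Integrate over $G/E$. The fibre of $\exp(\Lambda_\theta)B$ through $g\in B$ contains $\exp(\Lambda_\theta)g$. The fibre of $\exp(t\Lambda_\theta)B_\rho$ through $g\in B_\rho$ lies in $\exp(t\Lambda_\theta)(B_{2\rho}\cap E)g$, hence in $\exp(t^C\Lambda_\theta)g$.

2. Write $g_j=y_jk_j$ with $y_j\in E_1$, $k_j\in U$, and put $l_j=k_1\cdots k_{j-1}$. Then $\pi(l_j)\le\theta$ and
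\[
g_1\cdots g_t=\prod_{j=1}^t\bigl(l_jy_jl_j^{-1}\bigr)\cdot k_1\cdots k_t .
\]
The operator $e^{-\alpha(l_j)}\Ad_{l_j}$ on $\fg_\alpha$ is a product of at most $t$ bounded triangular matrices with diagonal entries of modulus one. Its norm is therefore at most $t^C$. Hence $\Ad_{l_j}$ maps the basis letters into $t^C\Lambda_\theta$. The same then holds for their brackets, and so for $\log y_j$. Now apply \eqref{BCH}.

Since $G_0$ has polynomial growth, $U^t$ is covered by $t^C$ right translates of $U$. The volume bound follows from part 1 and unimodularity.
\end{proof}

\begin{corollary}\label{cor-T}
For every $r\ge2$ there is an open set $T\subset B_{Cr}$ such that
\[
|B_rT|\le r^C|T|,\qquad |B_{jr}T|\le e^{Cjr}|T|\quad(j\ge1).
\]
\end{corollary}

\begin{proof}
Take $\theta=C_1r\mathbf 1$, with $C_1$ so large that $\pi\le\theta$ on $B_r$, and put $T=\exp(\Lambda_\theta)B$.

Let $X\in\fe$ have norm at most $t$, where $t\geq2$. Then $\exp X$ is a product of a bounded number of elements $\exp(\tau Y)$, with $Y$ a basis letter and $|\tau|\le Ct$. This follows from Chow's theorem and the dilations of the free nilpotent group on the basis letters. Each factor is conjugate to an element of $B$ by an element of $G_0$ of length at most $C\log t$. Hence $T\subset B_{Cr}$. The second inequality follows, because $|T|\ge|B|$ and balls grow at most exponentially.

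Part 2 of Proposition \ref{prop-box} and inversion give $B_r\subset U^{\lceil r\rceil}\exp(r^C\Lambda_\theta)$. So $B_rT$ is covered by $r^C$ left translates of $U\exp(r^C\Lambda_\theta)B$. Since $\Ad_U\Lambda_\theta\subset C\Lambda_\theta$, the first inequality follows from part 1.
\end{proof}

\subsection{A correlation inequality}

Proposition \ref{prop-box} shows that volume about $e^{w(\theta)}$ suffices to move freely over $K_\theta$. The next statement is a converse.

\begin{proposition}\label{prop-corr}
There are $\beta,C>0$ such that for every $n\in\mathcal N$, every bounded Borel set $F\subset G$ and all $g_\alpha\in G$,
\[
\Bigl|F\cap\bigcap_{\alpha:\,n_\alpha>0}Fg_\alpha^{-1}\Bigr|\le C\,|FB|^{1+\beta}\exp\Bigl(-\beta\sum_\alpha n_\alpha\,\alpha(g_\alpha)\Bigr).
\]
\end{proposition}

\begin{proof}
Denote the intersection by $A$. Put $\delta=|A|/|FB|\le1$ and $\lambda=\sum n_\alpha\alpha(g_\alpha)$. We may assume $\delta>0$.

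\emph{Step 1: a large determinant.} Fix a bracket basis of type $n$ and replace each occurrence of a letter by a separate variable. We get bracket words $b_1,\dots,b_d$, where $d=\dim\fe$, in $m=\sum n_\alpha$ variables. Let $\alpha_i$ be the root of the $i$th letter. The $m$-linear form
\[
J(X_1,\dots,X_m)=\det\bigl(b_1(X),\dots,b_d(X)\bigr)
\]
on $\fe$ does not vanish identically on $\prod_i\fg_{\alpha_i}$. We claim that there are $Y_i\in\fg_{\alpha_i}$ of norm less than one such that
\begin{equation}\label{bigdet}
|J(X_1,\dots,X_m)|\ge C^{-1}e^{\lambda},\qquad\text{where } X_i=\Ad_{g_{\alpha_i}}Y_i .
\end{equation}

Write $g_{\alpha_i}=y_ik_i$ with $y_i\in E$, $k_i\in G_0$. For a letter $Y$, the vector $\Ad_{y_i}Y-Y$ is a linear combination of brackets that contain $Y$ and at least one more letter. Expand $J(X)$ accordingly. A nonzero term containing such a bracket would give a bracket basis of type strictly greater than $n$. As $n$ is maximal,
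\[
J(X_1,\dots,X_m)=J(\Ad_{k_1}Y_1,\dots,\Ad_{k_m}Y_m).
\]
Now take bases of the spaces $\fg_{\alpha}\otimes\mathbb C$ in which $G_0$ is upper triangular. Among the $m$-tuples of basis vectors on which $J\neq0$, choose one with a minimal multi-index. On this tuple the operators $\Ad_{k_i}$ multiply $|J|$ by exactly $e^\lambda$. Passing to real and imaginary parts and rescaling, we obtain \eqref{bigdet}.

\emph{Step 2: a polynomial map.} Let $\mathfrak f$ be the free nilpotent Lie algebra of the same step as $\fe$, with generators $x_1,\dots,x_m$. By the theorems of Chow and Sard there are indices $i_1,\dots,i_p$ such that
\[
t\mapsto\log\bigl(\exp(t_1x_{i_1})\cdots\exp(t_px_{i_p})\bigr)\in\mathfrak f
\]
is a submersion at some point $t^0\in(-1,1)^p$. Compose this map with the homomorphism $\mathfrak f\to\fe$, $x_i\mapsto X_i$. We get a polynomial map $\Psi:\R^p\to\fe$ of bounded degree. The vectors $b_1(X),\dots,b_d(X)$ are the images under $d\Psi(t^0)$ of vectors that do not depend on $X$. By the Cauchy--Binet formula, some $d\times d$ minor $M$ of $d\Psi$ satisfies $|M(t^0)|\ge C^{-1}e^\lambda$.

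\emph{Step 3: refinement.} Fix an index $i$ and a Borel set $A'\subset A$. Let $A''$ consist of those $x\in A'$ for which
\[
\bigl|\{\tau\in[-1,1]:\ x\exp(\tau X_i)\in A'\}\bigr|<\delta/(2p).
\]
For $|\tau|\le1$ we have $A\exp(\tau X_i)\subset FBg_{\alpha_i}^{-1}$. Hence
\[
|A''|=\int_{FBg_{\alpha_i}^{-1}}\int_0^1 1_{A''}\bigl(x\exp(\tau X_i)\bigr)\,d\tau\,dx\le\frac{\delta}{2p}|FB|=\frac{|A|}{2p}.
\]
Here the inner integral is at most $\delta/(2p)$, by the definition of $A''$ applied at any point where the integrand is nonzero.

Starting from $A'=A$, replace $A'$ by $A'\setminus A''$ successively for $i=i_p,\dots,i_1$. At least half of $A$ survives. Let $x$ be a surviving point. Choosing $t_1,\dots,t_p$ in turn, we see that
\[
\mathcal S=\{t\in[-1,1]^p:\ x\exp\Psi(t)\in A\}
\]
has measure at least $(\delta/2p)^p$.

\emph{Step 4: change of variables.} By the Remez inequality \cite{BG}, a nonzero polynomial $M$ of degree at most $k$ satisfies $|\{|M|\le\varepsilon\max|M|\}|\le C\varepsilon^{1/k}$ on the cube. Therefore
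\[
\int_{\mathcal S}|M|\,dt\ge C^{-1}\delta^Ce^\lambda .
\]
Freeze the $p-d$ variables that do not label columns of $M$. By B\'ezout's theorem, each point of $\fe$ then has a bounded number of preimages at which $M\ne0$. By the area formula, the integral is at most $C$ times the Haar measure of $x^{-1}A\cap E$ in $E$. Integrating over $G/E$, we see that this measure is at most $C|(x^{-1}A\cap E)B|\le C|FB|$.

Thus $\delta^C\le C|FB|e^{-\lambda}$, which is the assertion. Since $\delta\le1$, one exponent serves for all $n\in\mathcal N$.
\end{proof}

\section{Further study of almost invariant sets}

We now attach to most points $x$ of an almost invariant set a polytope $K_{H(x)}$ that contains $\pi(x)$. This polytope will not change on a large ball about $x$.

\begin{proposition}\label{prop-loc}
Fix $C_0>0$. There is a constant $C$ such that the following holds for every $\eta\in(0,1)$ and all $R\ge R_0(\eta)$. Let $F\subset G$ be a bounded Borel set with
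\begin{equation}\label{almost}
0<|F|\le e^R,\qquad |Fg\setminus F|\le\frac{C_0}{R}|F|\quad(g\in B).
\end{equation}
Then there are a set $Y\subset F$ with $|Y|\ge(1-C\eta)|F|$ and a $C$-Lipschitz map $H:G\to\R^\cR$ such that for every $x\in Y$:
\begin{enumerate}
\item $H$ is constant on $xB_{\eta R/3}$;
\item $H(x)-\pi(x)\in(1+C\eta)R\,\Delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
No constant $C$ in this proof depends on $\eta$, $R$ or $F$. Put $r=\eta R$.

\emph{Step 1: removing thin parts.} Let $F'=\{x\in F:|F\cap xB|\ge|B|/2\}$. Integrating \eqref{almost} over $g\in B$ gives $|F\setminus F'|\le2C_0|F|/R$. Every $y\in F'B$ satisfies $|F\cap yB_2|\ge|B|/2$, so $|F'B|\le C|F|$. Replacing $F$ by $F'$ and increasing $C_0$, we may assume that $|FB|\le C|F|$.

\emph{Step 2: potentials.} Take $T$ from Corollary \ref{cor-T}. Write $\mathsf m_A$ for the uniform probability measure on a set $A$. Define probability measures
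\[
\mu=\tfrac12\,\mathsf m_{T^{-1}}+\sum_{j\ge1}2^{-j-1}\mathsf m_{B_{jr}T},\qquad
\nu=\sum_{k\ge0}2^{-k-1}\mu^{*k},
\]
and bounded functions
\[
u_\alpha(x)=\int 1_F(xg)\,e^{\beta\alpha(xg)}\,d\nu(g),
\]
with $\beta$ from Proposition \ref{prop-corr}. The measure $\nu$ gives mass $1/2$ to the identity, and $\mu*\nu\le2\nu$. Hence
\begin{equation}\label{super}
u_\alpha\ge\tfrac12e^{\beta\alpha}\ \text{ on }F,\qquad \int u_\alpha(xg)\,d\mu(g)\le2u_\alpha(x)\ \text{ on }G .
\end{equation}
On $F$ put $\ell_\alpha=\beta^{-1}\log u_\alpha$ and $\ell=(\ell_\alpha)$. Then $\ell\ge\pi-C\mathbf 1$.

\emph{Step 3: an upper bound for $w(\ell)$.} Let $n\in\mathcal N$. If $n_\alpha\ge1$, Jensen's inequality gives
\[
e^{\beta n_\alpha(\ell_\alpha(x)-\alpha(x))}\le\int1_F(xg)\,e^{\beta n_\alpha\alpha(g)}\,d\nu(g).
\]
Multiply these inequalities, recall that $\sum n_\alpha\alpha=0$, and integrate over $x\in F$. Proposition \ref{prop-corr} yields
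\[
\int_F\exp\Bigl(\beta\sum_\alpha n_\alpha\ell_\alpha\Bigr)\le C|FB|^{1+\beta}\le Ce^{\beta R}|F|.
\]
Thus $w(\ell)\le R+r$ outside a subset of $F$ of measure at most $Ce^{-\beta r}|F|$.

\emph{Step 4: slow variation.} Put $\bar u_\alpha(x)=\int u_\alpha(xt)\,d\mathsf m_T(t)$. By \eqref{super} and unimodularity,
\[
\iint_{xt\in F}\frac{u_\alpha(x)}{u_\alpha(xt)}\,d\mathsf m_T(t)\,dx
=\int_F\int\frac{u_\alpha(yt^{-1})}{u_\alpha(y)}\,d\mathsf m_T(t)\,dy\le4|F|.
\]
Since $T\subset B_{Cr}$, condition \eqref{almost} gives $|Ft\setminus F|\le C\eta|F|$ for $t\in T$. So the pairs $(x,t)\in F\times T$ with $u_\alpha(xt)<u_\alpha(x)/R$ have measure at most $(C\eta+4/R)|F|$. Together with Step 3, this gives a set $Y_0\subset F$ with $|Y_0|\ge(1-C\eta)|F|$ on which
\[
w(\ell)\le R+r,\qquad \bar u_\alpha\ge\frac{u_\alpha}{2R}\quad(\alpha\in\cR).
\]

Let $x,y\in Y_0$ and $\dist(x,y)<jr$. Then $xT\subset yB_{jr}T$, and \eqref{super} gives
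\[
u_\alpha(y)\ge2^{-j-2}\frac{|T|}{|B_{jr}T|}\,\bar u_\alpha(x)\ge\frac{2^{-j-3}}{R}\,\frac{|T|}{|B_{jr}T|}\,u_\alpha(x).
\]
The points $x$ and $y$ may be exchanged. By Corollary \ref{cor-T}, there is a constant $C_2$ such that
\begin{equation}\label{slow}
|\ell_\alpha(x)-\ell_\alpha(y)|\le
\begin{cases}
C_2\log R,&\dist(x,y)<r,\\
C_2\dist(x,y),&\dist(x,y)\ge r.
\end{cases}
\end{equation}

\emph{Step 5: rounding.} For $\tau\in[0,r)$, remove from $Y_0$ the points at which some $\ell_\alpha$ is within $C_2\log R$ of $\tau+r\Z$. On average over $\tau$, the removed measure is at most $Cr^{-1}|F|\log R$. Fix a value of $\tau$ for which this bound holds, and let $Y$ be the remaining set.

For $x\in Y$ let $H_\alpha(x)$ be the least element of $\tau+r\Z$ that exceeds $\ell_\alpha(x)$. Then $H\ge\ell+(C_2\log R)\mathbf 1\ge\pi$ and $w(H)\le R+Cr$ on $Y$. In view of \eqref{w-inv}, this is assertion 2.

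By \eqref{slow}, for $x,y\in Y$ we have $H(x)=H(y)$ if $\dist(x,y)<r$, and $|H(x)-H(y)|\le C\dist(x,y)$ otherwise. So we can extend $H$ by the value $H(x)$ to each ball $xB_{r/3}$, $x\in Y$. The extension is well defined and $3C$-Lipschitz. Finally, extend each coordinate to $G$ with the same Lipschitz constant.
\end{proof}

\section{On asymptotically isoperimetric sets}

\begin{theorem}[On asymptotically isoperimetric sets]\label{thm-sets}
Fix $\theta\in\Delta$ and $\varkappa''>\Ch(K_\theta)$. Both in $G$ and in $\Gamma$, for all large $R$ there is a set $F$ with
\[
\pi(F)\subset RK_\theta,\qquad 0<|F|\le R^Ce^R,\qquad P(F)\le\frac{\varkappa''}{R}|F|.
\]
\end{theorem}

\begin{proof}
Let $O$ be the interior of $K_\theta$, and write $\langle\cdot\rangle$ for the mean value over $O$. Shrinking a test function by a homothety, we find $\varphi\in C_c^\infty(O)$, $\varphi\geq0$, with $\langle h_{\bW}(-d\varphi)\rangle<\varkappa''\langle\varphi\rangle$.

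\emph{A set spread evenly over $RO$.} Fix a large $\rho\geq1$. Put $\sigma(a)=\exp(\iota a)$, where $\iota:\fa\to\fg$ is a linear right inverse of $d\pi$, and
\[
\Sigma=\ker\pi\cap\sigma(RO)B_\rho\,\sigma(RO)^{-1},\qquad V_j=\Sigma^j\sigma(RO)\quad(j\ge1).
\]
The sets $V_j$ are open and increasing, $|V_1|\ge|B|$, and
\[
V_jB_\rho\cap\pi^{-1}(RO)\subset V_{j+1}.
\]
In the coordinates $y\sigma(a)$, $y\in\ker\pi$, Haar measure on $G$ is the product of Haar measures. Hence $\pi$ maps the uniform measure on $V_j$ to the uniform measure on $RO$.

The polytope $K_\theta$ is convex and contains $0$. So for $j\le R^3+1$, each point of $V_j$ is a product of at most $CR^4$ elements of $B$ whose partial products satisfy $\pi\le R\theta+C\mathbf 1$. By Proposition \ref{prop-box}, $|V_j|\le R^Ce^R$. Consequently $|V_{j+1}|\le(1+CR^{-2})|V_j|$ for some $j\le R^3$. For this $j$ put $V=V_j$ and $V'=V_{j+1}\setminus V_j$. Then $|V'|\le CR^{-2}|V|$.

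\emph{The group $G$.} Put $f(x)=(1-\dist(x,V))_+\,\varphi(\pi(x)/R)$. This function is $C$-Lipschitz, equals $\varphi(\pi/R)$ on $V$, and vanishes outside $V\cup V'$. Thus
\[
\int f\ge|V|\langle\varphi\rangle,\qquad \int h_W(-df)\le\frac{|V|}{R}\Bigl(\langle h_{\bW}(-d\varphi)\rangle+\frac CR\Bigr).
\]
By the coarea formula, one of the sets $\{f>t\}$, $t>0$, has the required properties.

\emph{The group $\Gamma$.} Fix $\varepsilon>0$. The expression minimized in \eqref{cell} is continuous in $\xi$ and convex in $q$. A partition of unity therefore gives $\Gamma_0$-invariant functions $q_a$, smooth and compactly supported in $a\in O$, that attain \eqref{cell} for $\xi=-d\varphi(a)$ up to $\varepsilon$. Let $F_1$ be the union of the cells $\gamma Q$ with $\gamma D\cap V\ne\varnothing$, and put
\[
f(x)=1_{F_1}(x)\bigl(\varphi(a)-R^{-1}q_a(x)\bigr)_+,\qquad a=\pi(x)/R .
\]

Only cells with $a$ in a fixed compact subset of $O$ contribute. If $\gamma Q$ is such a cell of $F_1$, or is adjacent to one, then $\gamma D\subset V\cup V'$ by the choice of $\rho$. It follows that at most $C|V'|$ points of $\partial F_1$ have $f\neq0$. It also follows that the sum over these cells of a continuous function of $a$, compactly supported in $O$, is $|V|$ times its mean value, up to $o(|V|)$. Taylor's formula at the points of $F_1\setminus\partial F_1$ now gives
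\begin{gather*}
\sum_xf(x)=|Q||V|\bigl(\langle\varphi\rangle+o(1)\bigr),\\
\sum_x\max_{s\in S}\bigl(f(x)-f(xs)\bigr)_+\le\frac{|Q||V|}{R}\bigl(\langle h_{\bW}(-d\varphi)\rangle+\varepsilon+o(1)\bigr).
\end{gather*}
The last sum equals $\int_0^\infty|\partial\{f>t\}|\,dt$. For small $\varepsilon$, one of the sets $\{f>t\}$ again has the required properties.
\end{proof}

\begin{corollary}\label{cor-upper}
Both in $G$ and in $\Gamma$, $\limsup_{v\to\infty}I(v)\log v/v\le\varkappa$.
\end{corollary}

\begin{proof}
Let $\varkappa''>\varkappa$, and apply the theorem with a suitable $\theta$ and $R=\log v-\sqrt{\log v}$. Take $\lfloor v/|F|\rfloor$ disjoint left translates of $F$. The missing volume is at most $R^Ce^R=o(v/\log v)$. Supply it by disjoint balls of radius at most one, or by single points in $\Gamma$. Their total perimeter is $o(v/\log v)$.
\end{proof}

\section{On isoperimetric relations}

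\begin{theorem}[On the isoperimetric relation for Lie groups]\label{thm-lie}
Let $G$ be a simply connected unimodular solvable Lie group of exponential growth. Let $W\subset\fg$ be a compact convex set that contains $0$ in its relative interior and generates $\fg$. Then
\[
\lim_{v\to\infty}\frac{I(v)\log v}{v}=\varkappa,
\]
where $\varkappa$ is given by \eqref{FP} with $\bW=d\pi(W)$.
\end{theorem}

\begin{proof}
By Corollary \ref{cor-upper}, only the lower bound remains. Fix $0<\varkappa'<\varkappa$ and take $\zeta_j,\bar\omega_j$ from Proposition \ref{prop-cal}. Choose $\omega_j\in W$ with $d\pi(\omega_j)=\bar\omega_j$, and regard them as left-invariant vector fields. They have zero divergence because $G$ is unimodular.

Let $|F|=e^R$. We may assume $P(F)\le\varkappa|F|/R$. For $\omega\in W$ we have $|F\exp\omega\setminus F|\le P(F)$. By Chow's theorem, every $g\in B$ is a product of a bounded number of such elements $\exp\omega$. So \eqref{almost} holds with a fixed $C_0$.

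For small $\eta$ and large $R$, take $Y$ and $H$ from Proposition \ref{prop-loc}. Let $R'=(1+C\eta)R$ be the factor in its assertion 2, and put
\[
\Theta=\frac{H-\pi}{R'},\qquad Z=\sum_j(\zeta_j\circ\Theta)\,\omega_j .
\]
The field $Z$ is Lipschitz, takes values in $W$, and satisfies $|\Div Z|\le C/R$. If $x\in Y$, then $H$ is constant near $x$ and $\Theta(x)\in\Delta$. Hence
\[
\Div Z(x)=-\frac1{R'}\sum_jd\zeta_j|_{\Theta(x)}(\bar\omega_j)>\frac{\varkappa'}{R'} .
\]
By the divergence theorem,
\[
P(F)\ge\int_F\Div Z\ge\frac{\varkappa'}{R'}|Y|-\frac CR|F\setminus Y|\ge(\varkappa'-C\eta)\frac{|F|}{R}.
\]
The constant $C$ does not depend on $\eta$. Let $R\to\infty$, then $\eta\to0$, and finally $\varkappa'\to\varkappa$.
\end{proof}

\begin{theorem}[On the isoperimetric relation for polycyclic groups]\label{thm-discrete}
Let $\Gamma$ be a virtually polycyclic group of exponential growth with any finite symmetric generating set. Then
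\[
\lim_{v\to\infty}\frac{I(v)\log v}{v}=\lim_{n\to\infty}\frac{\log\Fol(n)}{n}=\varkappa,
\]
where $\varkappa$ is given by \eqref{FP} with $\bW$ the polytope of mean drifts.
\end{theorem}

\begin{proof}
Fix $\varkappa'$, $\zeta_j$, $\bar\omega_j$ as before. Choose invariant flows $\omega_j$ with zero divergence and mean drifts $\bar\omega_j$. Let $F\subset\Gamma$ satisfy $|F|=e^R$ and $|\partial F|\le\varkappa|F|/R$.

Put $F_0=\{\gamma\in\Gamma_0:\gamma Q\subset F\}$. Every point of $F\setminus F_0Q$ is within bounded distance of $\partial F$. So is every point of $F_0\gamma'\setminus F_0$, for a fixed $\gamma'\in\Gamma_0$. These sets therefore have at most $C|\partial F|$ elements. Since $DB$ meets only finitely many translates $\gamma'D$, the set $F_0D\subset G$ satisfies \eqref{almost} with a fixed $C_0$.

Apply Proposition \ref{prop-loc} to $F_0D$, and define $R'$ and $\Theta$ as in the previous proof. Consider the flow $\omega(x,s)=\sum_j\zeta_j(\Theta(x))\,\omega_j(x,s)$. Since $\Div\omega_j=0$,
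\[
\Div\omega(x)=\sum_{j,s}\bigl(\zeta_j(\Theta(x))-\zeta_j(\Theta(xs^{-1}))\bigr)\,\omega_j(xs^{-1},s).
\]
In particular $|\Div\omega|\le C/R$.

Call a cell $\gamma Q$ good if $\gamma D$ meets $Y$. The good cells lie in $F$ and contain at least $(1-C\eta)|F|$ points. The map $H$ is constant on a good cell and its neighbours, and $\Theta(\gamma)$ is within $C/R$ of $\Delta$. Taylor's formula and the invariance of $\omega_j$ give, for a good cell,
\[
\frac1{|Q|}\sum_{x\in\gamma Q}\Div\omega(x)\ge-\frac1{R'}\sum_jd\zeta_j|_{\Theta(\gamma)}(\bar\omega_j)-\frac C{R^2}\ge\frac{\varkappa'}{R'}-\frac C{R^2}.
\]
By \eqref{flow}, $|\partial F|\ge(\varkappa'-C\eta)|F|/R$ for large $R$. Together with Corollary \ref{cor-upper}, this gives the first limit. The second follows from it, because $I(v)\ge1$ forces $\Fol(n)\to\infty$.
\end{proof}

It is instructive to compare this with the Lobachevsky plane \cite{Myr}. There the only root gives a half-line in place of $K_\theta$, and the leading term of $I$ is linear. On a unimodular group the roots sum to zero, so they bound a polytope. The Finsler structure then enters the leading term only through its projection $\bW$.

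\section{Examples}

\begin{proposition}
Let $G=\R^m\rtimes_A\R$, where $A$ has trace zero and eigenvalues $\lambda_i$, and suppose that $\mathsf h=\sum_i(\operatorname{Re}\lambda_i)_+>0$. Let $[-M_-,M_+]$ be the projection of $W$ to the last coordinate. Then
\[
\varkappa=(M_++M_-)\,\mathsf h .
\]
In particular, $I(v)\sim2v/\log v$ in $\mathrm{Sol}$ with the metric $e^{2z}dx^2+e^{-2z}dy^2+dz^2$.
\end{proposition}

\begin{proof}
Identify $\fa$ with the last coordinate axis. Then $K_\theta$ is an interval. If its length is $L$, then $\Ch(K_\theta)=(M_++M_-)/L$. The ideal $\fe$ is abelian, so the least value of $w(\theta)$ that allows length $L$ is $\mathsf hL$.
\end{proof}

\begin{remark}
Let $M\in GL(m,\Z)$ define a torus automorphism of topological entropy $\mathsf h>0$. For $\Gamma=\Z^m\rtimes_M\Z$ with its standard generators we have $\bW=[-1,1]$. The same computation gives
\[
\Fol(n)=e^{(2\mathsf h+o(1))n}.
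\]
\end{remark}

\begin{remark}
The constant depends on the brackets as well as on the eigenvalues. Let $\fg$ have the basis $T,X,Y,Z$ with nonzero brackets $[T,X]=X$, $[T,Y]=-Y$, $[X,Y]=Z$. The bracket basis $X,Y,[X,Y]$ has type $(2,2)$, so $\varkappa=2(M_++M_-)$, where $[-M_-,M_+]$ is the projection of $W$ to the $T$-coordinate. The group $\mathrm{Sol}\times\R$ has the same eigenvalues, but there $\varkappa=M_++M_-$.
\end{remark}

\begin{remark}
Let $G=\R^3\rtimes\{a\in\R^3:a_1+a_2+a_3=0\}$, with the metric $\sum(e^{-2a_i}dx_i^2+da_i^2)$. For $w(\theta)=1$ the polytope $K_\theta$ is an equilateral triangle of side $\sqrt2$. A triangle of perimeter $L$ and area $A$ has Cheeger constant $(L+\sqrt{4\pi A})/(2A)$ \cite{KL}, where $\pi$ now denotes the usual number. Hence
\[
I(v)\sim\Bigl(\sqrt6+\sqrt{2\pi/\sqrt3}\,\Bigr)\frac{v}{\log v}.
\]
The optimal base in \eqref{FP} is here a triangle with rounded corners.
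\end{remark}

\begin{thebibliography}{99}
\bibitem{BG} Yu.~Brudnyi, M.~Ganzburg, On an extremal problem for polynomials in $n$ variables, Math. USSR Izv. 7 (1973).
\bibitem{Chr} M.~Christ, Convolution, curvature, and combinatorics: a case study, Int. Math. Res. Not. (1998).
\bibitem{CSC} T.~Coulhon, L.~Saloff-Coste, Isop\'erim\'etrie pour les groupes et les vari\'et\'es, Rev. Mat. Iberoam. 9 (1993).
\bibitem{DM} B.~Daniel, P.~Mira, Existence and uniqueness of constant mean curvature spheres in $\mathrm{Sol}_3$, J. Reine Angew. Math. 685 (2013).
\bibitem{EM} J.~M.~Espinar, P.~Mira, The isoperimetric problem in the Riemannian Heisenberg 3-space, arXiv:2611.08309.
\bibitem{Gui} Y.~Guivarc'h, Croissance polynomiale et p\'eriodes des fonctions harmoniques, Bull. Soc. Math. France 101 (1973).
\bibitem{Jen} J.~W.~Jenkins, Growth of connected locally compact groups, J. Funct. Anal. 12 (1973).
\bibitem{KL} B.~Kawohl, T.~Lachand-Robert, Characterization of Cheeger sets for convex subsets of the plane, Pacific J. Math. 225 (2006).
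\bibitem{MMPR} W.~H.~Meeks III, P.~Mira, J.~P\'erez, A.~Ros, Isoperimetric domains of large volume in homogeneous three-manifolds, Adv. Math. 264 (2014).
\bibitem{Muk} M.~Mukherjee, Sharp isoperimetry in groups of polynomial growth, arXiv:2611.09443.
\bibitem{Myr} V.~A.~Myrikova, On an isoperimetric problem on the Lobachevsky plane with a left-invariant Finsler structure (in Russian), arXiv:2204.05020.
\bibitem{NSW} A.~Nagel, E.~M.~Stein, S.~Wainger, Balls and metrics defined by vector fields I, Acta Math. 155 (1985).
\bibitem{Osi} D.~V.~Osin, Exponential radicals of solvable Lie groups, J. Algebra 248 (2002).
\bibitem{Pan} P.~Pansu, Profil isop\'erim\'etrique, m\'etriques p\'eriodiques et formes d'\'equilibre des cristaux, ESAIM Control Optim. Calc. Var. 4 (1999).
\bibitem{Pit1} C.~Pittet, F\o lner sequences in polycyclic groups, Rev. Mat. Iberoam. 11 (1995).
\bibitem{Pit2} C.~Pittet, The isoperimetric profile of homogeneous Riemannian manifolds, J. Differential Geom. 54 (2000).
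\bibitem{PS} C.~Pittet, B.~Stankov, Coulhon Saloff-Coste isoperimetric inequalities for finitely generated groups, preprint (2022).
\bibitem{Rag} M.~S.~Raghunathan, Discrete Subgroups of Lie Groups, Springer, 1972.
\bibitem{Sta} B.~Stankov, Exact descriptions of F\o lner functions and sets on wreath products and Baumslag--Solitar groups, preprint (2021).
\bibitem{TW} T.~Tao, J.~Wright, $L^p$ improving bounds for averages along curves, J. Amer. Math. Soc. 16 (2003).
\bibitem{Tes} R.~Tessera, Asymptotic isoperimetry on groups and uniform embeddings into Banach spaces, Comment. Math. Helv. 86 (2011).
\end{thebibliography}

\end{document}
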